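\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Av}{\mathop{\mathbb{E}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Modular symbols with a single denominator]{\textbf{Generation and residual distribution of modular symbols with a single prime denominator}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67; Secondary 11F06, 11N35, 37A17.}
\keywords{modular symbols, homology of modular curves, residual equidistribution, non-vanishing modulo $\ell$, expanders, large sieve}

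\begin{abstract}
We study the modular symbols of the fractions $a/q$ for one large prime $q$, without averaging over $q$ and without exceptional denominators. We show that they generate a subgroup of the integral homology of the modular curve whose index is bounded independently of $q$. Any proportion $\rho$ of the numerators already gives index at most $\rho^{-1}$ up to a logarithmic factor. This proves the homological form of a conjecture of Bettin et al.\ for prime denominators, away from finitely many primes $\ell$. In the direction of a conjecture of Mazur and Rubin, we show that for every large prime $q$ the symbols of an elliptic curve are $\varepsilon$-close to equidistributed modulo all but $O(\varepsilon^{-2}\log Q)$ of the primes $\ell\le Q$. As an application, for all large primes $\ell$ and $q$ with $\ell\nmid q-1$, an elliptic curve over $\Q$ has twists of conductor $q$ whose algebraic central $L$-values are $\ell$-adic units.
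\end{abstract}
\maketitle

\section{Introduction}

As real numbers, the modular symbols with a given large denominator are by now well understood. Their variance is known for prime denominators (\cite{BFKMMS}), and central limit theorems are available (\cite{FD}).

Much less is known about their divisibility. The general results either allow a set of exceptional denominators, or average over the denominator, or require it to be a high power of a fixed prime. The present paper gives results which hold for \emph{every} large prime denominator.

\head{General setup.} Fix $N\ge1$ and a group $\Gamma$ with $\Gamma_1(N)\subseteq\Gamma\subseteq\Gamma_0(N)$, such that the compact modular curve $X$ of $\Gamma$ has positive genus. For $\Gamma$-equivalent cusps $r,r'$, let $\{r,r'\}\in H_1(X,\Z)$ be the class of the geodesic from $r$ to $r'$. The class $[\gamma]:=\{r,\gamma r\}$ does not depend on $r$, and $\gamma\mapsto[\gamma]$ is a homomorphism of $\Gamma$ onto $H_1(X,\Z)$ which vanishes on parabolic elements (\cite{M}).

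If $(q,N)=1$, all reduced fractions $a/q$ are $\Gamma$-equivalent. We fix a surjective homomorphism $\psi:H_1(X,\Z)\to\Z^d$, $d\ge1$, and study the \emph{modular symbols}
\[
m_q(a):=\psi(\{1/q,a/q\})\in\Z^d,\qquad a\in(\Z/q\Z)^\times .
\]
The main cases are those in which $\psi$ is an isomorphism, or in which $d=1$ and $\psi$ is the plus or minus period map of an elliptic curve.

Constants $c,C>0$, and those implied by $\ll$ and $O$, depend only on $\Gamma$ and $\psi$, and may change from line to line. We write $e(t):=e^{2\pi it}$, and $\Av$ for the uniform average over a finite set. The maximum norm on $\R^d$ is $|\cdot|$, and $\|\cdot\|$ is the corresponding distance from $0$ in $\T^d:=\R^d/\Z^d$. The letter $\ell$ always denotes a prime.

\head{Two conjectures about a single denominator.} In connection with Weil's converse theorem, Bettin et al.\ conjectured that, for every large $q$ coprime to $N$, the matrices in $\Gamma_0(N)$ with upper left entry $q$ generate a group containing $\Gamma_1(N)$, see Conjecture 3.1 of \cite{Betal}. On the level of homology this predicts that the classes $\{0,a/q\}$ generate a subgroup of $H_1(X_0(N),\Z)$ whose index divides $\varphi(N)$.

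Mazur and Rubin conjectured that the symbols of an elliptic curve become equidistributed modulo $\ell$ as $q\to\infty$, if $\ell$ is an odd prime of good ordinary reduction with irreducible residual representation. See Conjecture B of \cite{LS} and Section 1.3 of \cite{HY}.

\head{The results of \cite{Betal}, \cite{LS}, \cite{CN}, and \cite{HY}.} Theorem 3.2 of \cite{Betal} proves the first conjecture for a set of integers $q$, and a set of primes $q$, of density one. Its proof needs a shift of $q$ to have divisors in prescribed residue classes. Lee and Sun \cite{LS}, and Constantinescu and Nordentoft \cite{CN}, prove the second conjecture on average over $q$, and \cite{CN} also treats some Eisenstein cases without averaging. The paper \cite{LS} deduces non-vanishing results modulo $\ell$ for twists whose modulus varies. Very recently, He and Yan \cite{HY} showed that, for a fixed prime $p$ and large $n$, the symbols with denominator $p^n$ attain every admissible residue.

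For an individual prime $q$, the variance formula of \cite{BFKMMS} shows that the symbols of an elliptic curve are not constant. As they are $O(\log q)$, they are then not constant modulo any $\ell\ge C\log q$. This says nothing about a fixed $\ell$.

\head{Outline of results.} We show that for every large prime $q$ the symbols $m_q(a)$ generate a subgroup of bounded index, and that any positive proportion of them does so (Theorem \ref{T_gen}). Bounded index also holds for composite $q$ with $\varphi(q)/q$ close to $1$ (Theorem \ref{T_comp}). We then turn to frequencies. For every large prime $q$, no residue class is over-represented by more than a logarithmic factor, and the symbols are close to equidistributed modulo most primes (Theorem \ref{T_dist}). Theorems \ref{T_gen} and \ref{T_dist} both follow from a large sieve inequality, Theorem \ref{T_sieve}. Consequences for twisted $L$-values are given in Theorem \ref{T_L}.

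We do not prove either conjecture in full. Remarks \ref{R_gen} and \ref{R_dist} say what is missing.

The proofs cut the geodesic from $\infty$ to $a/q$ in the middle. One half varies slowly under $a\mapsto a+1$, the other under the opposite unipotent map, and expansion in $\SL_2(\F_q)$ makes two such functions nearly independent. This use of the work of Bourgain and Gamburd \cite{BG} is due to Shkredov \cite{Sh} and to Moshchevitin, Murphy and Shkredov \cite{MMS}. A splitting of modular symbols into two cutoff sums also appears in \cite{FD}.

The difficulty in our situation is that independence requires discarding a piece in the middle. This is harmless for real limit laws, but it changes every residue. We deal with this piece by positivity, at the cost of a logarithm.

\section{How much of the homology one denominator generates}

\noindent\textbf{Prime denominators.} Our first result allows an arbitrary set of numerators of positive density.

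\begin{theorem}[\textbf{Generation up to bounded index}]\label{T_gen}
Let $\rho\in(0,1]$, and let $q$ be a prime which is large enough in terms of $\Gamma,\psi,\rho$. Suppose that $B\subseteq\F_q^\times$ has at least $\rho(q-1)$ elements. Then the differences $m_q(a)-m_q(a')$ with $a,a'\in B$ generate a subgroup of $\Z^d$ of index at most
\begin{equation}\label{E_index}
C\rho^{-1}\bigl(\log(2/\rho)\bigr)^d .
\end{equation}
In particular, there are $q_0,\ell_0$, depending only on $\Gamma$, such that for all primes $q\ge q_0$ and $\ell\ge\ell_0$ the classes $\{1/q,a/q\}$ span $H_1(X,\F_\ell)$.
\end{theorem}

\begin{remark}[\textbf{Scope of the theorem}]\label{R_gen}
\textbf{a)} The bound (\ref{E_index}) is sharp up to the logarithm. Indeed, any subgroup of index $\lfloor1/\rho\rfloor$ has a coset which contains $m_q(a)$ for a proportion at least $\rho$ of the numerators.

\noindent\textbf{b)} The threshold $q_0$ does not depend on $\ell$.

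\noindent\textbf{c)} Compared with the homological prediction of \cite{Betal}, we have an unspecified constant in place of $\varphi(N)$. The finitely many primes $\ell<\ell_0$ remain open, and so does the conjecture about the matrix group itself.
\end{remark}

\head{Composite denominators.} A second argument covers further denominators, provided that all numerators are used.

\begin{theorem}[\textbf{Denominators with few small prime factors}]\label{T_comp}
There is $\eta>0$, depending only on $\Gamma$ and $\psi$, with the following property. If $q\ge2$ is coprime to $N$ and $\varphi(q)\ge(1-\eta)q$, then the $m_q(a)$ generate a subgroup of $\Z^d$ of index at most $C$.
\end{theorem}

Both theorems are proved in Section \ref{S_proofs}.

\section{Equidistribution modulo most primes}

\noindent\textbf{Frequencies of residue classes.} For $M\ge2$ and $r\in(\Z/M\Z)^d$, let $\nu_{q,M}(r)$ be the proportion of $a\in\F_q^\times$ with $m_q(a)\equiv r \pmod M$. Set
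\[
\Delta_q(M):=\sum_{r}\bigl|\nu_{q,M}(r)-M^{-d}\bigr|,\qquad
S_q(\theta):=\Av_{a\in\F_q^\times}e(\theta\cdot m_q(a))\quad(\theta\in\T^d).
\]
Equidistribution modulo $\ell$ means that $\Delta_q(\ell)\to0$. Equivalently, $S_q(\theta)\to0$ for all $\theta$ of order $\ell$.

\begin{theorem}[\textbf{Every prime denominator, most moduli}]\label{T_dist}
Let $Q\ge2$, and let $q$ be a prime which is large enough in terms of $\Gamma,\psi,Q$.

\noindent\textbf{a)} For $2\le M\le Q$ and all $r$, we have $\nu_{q,M}(r)\le C(\log M)^dM^{-d}$.

\noindent\textbf{b)} We have
\[
\sum_{\ell\le Q}\Delta_q(\ell)^2\le C(\log Q)^d .
\]
Hence $\Delta_q(\ell)\le\varepsilon$ for all but at most $C\varepsilon^{-2}(\log Q)^d$ primes $\ell\le Q$.

\noindent\textbf{c)} For $\varepsilon\in(0,1]$, at most $C\varepsilon^{-2}(\log(2/\varepsilon))^d$ points $\theta\in\T^d$ of order at most $Q$ satisfy $|S_q(\theta)|\ge\varepsilon$.
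\end{theorem}

\begin{remark}[\textbf{Comparison with the Mazur--Rubin conjecture}]\label{R_dist}
The bound in c) does not depend on $Q$. However, the exceptions in b) and c) may depend on $q$. The theorem therefore does not give $\Delta_q(\ell)\to0$ for a prescribed $\ell$.
\end{remark}

\head{A large sieve inequality.} Call $\Theta\subseteq\T^d$ \emph{$\delta$-separated} if $\|\theta-\theta'\|\ge\delta$ for distinct $\theta,\theta'\in\Theta$. Our main estimate is

\begin{theorem}[\textbf{Large sieve for a single denominator}]\label{T_sieve}
Let $\delta>0$, and let $q$ be a prime which is large enough in terms of $\Gamma,\psi,\delta$. Then, for every $\delta$-separated set $\Theta\subseteq\T^d$ with $K\ge1$ elements and all complex numbers $c_\theta$,
\begin{equation}\label{E_sieve}
\Av_{a\in\F_q^\times}\Bigl|\sum_{\theta\in\Theta}c_\theta\,e(\theta\cdot m_q(a))\Bigr|^2\le C(\log 2K)^d\sum_{\theta\in\Theta}|c_\theta|^2 .
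\end{equation}
\end{theorem}

It is essential that $C$ does not depend on $\delta$.

\section{Proof of the large sieve inequality}

\noindent\textbf{The two halves of a symbol.} Every real cohomology class of $X$ is the real part of a holomorphic differential. Hence there are cusp forms $f_1,\dots,f_d$ of weight two for $\Gamma$ such that the $\R^d$-valued function
\[
u(z):=\Bigl(\operatorname{Re}\int_{i\infty}^z2\pi i f_j(w)\,dw\Bigr)_{1\le j\le d}
\]
on the upper half-plane satisfies
\begin{equation}\label{E_equiv}
u(\gamma z)=u(z)+\psi[\gamma]\qquad\text{for }\gamma\in\Gamma .
\end{equation}
In particular $u$ has period $1$. Since $\operatorname{Im}(z)|f_j(z)|$ is bounded, $u$ is Lipschitz for the hyperbolic metric. We use the matrices
\[
T:=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
W:=\begin{pmatrix}0&-1\\N&0\end{pmatrix},\qquad
T':=W^{-1}TW=WTW^{-1}=\begin{pmatrix}1&0\\-N&1\end{pmatrix}.
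\]
For $q$ coprime to $N$, put
\[
y_0:=\frac1{q\sqrt N},\qquad z_a:=\frac aq+iy_0\quad(a\in\Z).
\]
If $a$ is a unit modulo $q$, let $a^*:=-(Na)^{-1} \bmod q$. This is the image of $a$ under the action of $W$ on $\PP^1(\Z/q\Z)$. The following identity is the one behind the functional equation of twisted $L$-functions.

\begin{lemma}[\textbf{Splitting at the midpoint}]\label{L_split}
Let $(q,N)=1$. There is a hyperbolic isometry $\sigma$ such that $v:=u\circ\sigma$ has period $1$ and
\begin{equation}\label{E_split}
m_q(a)=u(z_a)-v(z_{a^*})\qquad\text{for }a\in(\Z/q\Z)^\times .
\end{equation}
\end{lemma}

\begin{proof}
For an integer $a$ coprime to $q$ choose integers $b,k$ with $kq-Nab=1$, so that $b\equiv a^*$. Let
\[
\gamma_a:=\begin{pmatrix}k&a\\Nb&q\end{pmatrix}\in\Gamma_0(N),\qquad\sigma:=\gamma_1W .
\]
Then $\sigma T\sigma^{-1}=\gamma_1T'\gamma_1^{-1}$ is a parabolic element of $\Gamma_1(N)$, so $v$ has period $1$. The matrix $\gamma_a\gamma_1^{-1}$ lies in $\Gamma_1(N)$ and maps $1/q$ to $a/q$. Therefore $\psi[\gamma_a\gamma_1^{-1}]=m_q(a)$. Finally,
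\[
\gamma_aW\Bigl(\frac bq+it\Bigr)=\frac aq+\frac{i}{Nq^2t}\qquad\text{for }t>0 .
\]
Taking $t=y_0$ gives $z_a=\gamma_a\gamma_1^{-1}\sigma z_b$. Now apply (\ref{E_equiv}).
\end{proof}

\head{Decoupling by expansion.} We need a spectral gap which improves polynomially with the number of generators. Estimates of this kind are in \cite{Sh} and \cite{MMS}. To have one for our generators, we derive it by the argument of \cite{BG} from Proposition 2 of that paper, which reads as follows.

\medskip\noindent\textbf{Theorem BG (Flattening).} \emph{For $\beta\in(0,3/4)$ there is $\beta'>0$ such that the following holds for all large primes $q$. Let $\nu$ be a symmetric probability on $\SL_2(\F_q)$ with $\|\nu\|_\infty<q^{-\beta}$ and $\|\nu\|_2>q^{-3/2+\beta}$. Assume that $(\nu*\nu)(G_0)<q^{-\beta}$ for all proper subgroups $G_0$. Then $\|\nu*\nu\|_2<q^{-\beta'}\|\nu\|_2$.}

\medskip
Here the norms refer to counting measure. Put $g_j:=T^{2j}(T')^{2j}$ for $j\ge1$.

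\begin{lemma}[\textbf{A large spectral gap}]\label{L_gap}
There are an absolute constant $\kappa\in(0,1]$ and an integer $H_0=H_0(N)\ge64$ with the following property. If $H\ge H_0$ is an integer and the prime $q$ is large in terms of $H$ and $N$, then the operator
\[
(AF)(x):=\frac1H\sum_{j=1}^HF(g_jx)
\]
has $L_2$-norm at most $H^{-\kappa}$ on the functions of mean zero on $\PP^1(\F_q)$.
\end{lemma}

\begin{proof}
\textbf{(i)} By Sanov's theorem, $T^2$ and $(T')^2$ are free generators of a free group. In a reduced word in the $g_j$, adjacent syllables merge only inside $g_ig_j^{-1}$ or $g_i^{-1}g_j$ with $i\ne j$, and then they do not cancel. So $g_1,\dots,g_H$ freely generate a free group $\Lambda$. Lengths will refer to these generators.

Let $\mu_0$ be the uniform probability on $\{g_1,\dots,g_H\}$, let $\check\mu_0$ be its image under inversion, and put $\mu:=\check\mu_0*\mu_0$. By Kesten's theorem \cite{K}, convolution with $(\mu_0+\check\mu_0)/2$ has norm $\sqrt{2H-1}/H$ on $\ell^2(\Lambda)$. By positivity, convolution with $\mu$ has norm at most $8/H\le H^{-1/2}$. So all atoms of $\mu^{*n}$ have mass at most $H^{-n/2}$.

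Choose $H_0$ so large that the matrices $g_j^{\pm1}$, $j\le H$, have norm at most $H^3$. Set $n:=\lfloor\log q/(200\log H)\rfloor$. Words of length at most $64n$ have entries of modulus at most $q^{0.96}$, so reduction modulo $q$ is injective on them. Let $\nu$ be the reduction of $\mu^{*n}$, and let $\beta:=1/500$. Then $\|\nu\|_\infty\le H^{1/2}q^{-1/400}<q^{-\beta}$ for large $q$.

\smallskip\noindent\textbf{(ii)} Let $G_0$ be a proper subgroup of $\SL_2(\F_q)$, and let $\Sigma$ be the set of words of length at most $4n$ whose reductions lie in $G_0$. By Dickson's classification, $G_0$ has order at most $120$ or is metabelian. In the first case $|\Sigma|\le120$.

In the second case, for $x,y\in\Sigma$ the word $[[x,y],[x^{-1},y]]$ is trivial modulo $q$. Its length is at most $64n$, so it is trivial in $\Lambda$. Two non-commuting elements of a free group satisfy no nontrivial relation, so $x$ and $y$ commute. Thus $\Sigma$ lies in a cyclic group, and $|\Sigma|\le8n+1$. In both cases
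\[
(\nu*\nu)(G_0)\le|\Sigma|\,H^{-n}<q^{-\beta}\qquad\text{for large }q .
\]

\noindent\textbf{(iii)} The bounds from (i) and (ii) remain true when $\nu$ is replaced by a convolution power. For (ii), this is because $\nu^{*2k}(G_0)$ is the squared $\ell^2$-norm of the image of $\nu^{*k}$ in the coset space, which does not increase with $k$. Repeated use of Theorem BG gives an absolute constant $s$ such that $\|\nu^{*2^s}\|_2\le q^{-3/2+\beta}$.

Let $\lambda$ be the norm of $\mu$ in a nontrivial irreducible representation of $\SL_2(\F_q)$. Such a representation has dimension at least $(q-1)/2$, so Plancherel's formula gives
\[
\tfrac{q-1}2\,\lambda^{2^{s+1}n}\le q^3\|\nu^{*2^s}\|_2^2\le q^{2\beta}.
\]
Hence $\lambda^{2^{s+1}n}\le q^{-1/2}\le H^{-100n}$. On functions of mean zero, $\|A\|^2$ is at most the largest such $\lambda$, and the lemma follows.
\end{proof}

\begin{lemma}[\textbf{Slowly varying functions of $a$ and of $a^*$}]\label{L_dec}
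Let $H$ and $q$ be as in Lemma \ref{L_gap}. Suppose that $F,G:\F_q\to\mathbb C$ are bounded by $1$, and that $|F(a+1)-F(a)|\le\tau$ and $|G(a+1)-G(a)|\le\tau$ for all $a$. Then
\[
\Bigl|\Av_{a\in\F_q^\times}F(a)G(a^*)\Bigr|\le2\Bigl(\bigl|\Av_{a\in\F_q}F(a)\bigr|+H^{-\kappa}+4H\tau\Bigr).
\]
\end{lemma}

\begin{proof}
Extend $F$ and $G$ to $\PP^1(\F_q)$ by the value $0$ at $\infty$, and put $G^*:=G\circ W$. Then $|F\circ T-F|\le\tau$ and $|G^*\circ T'-G^*|\le\tau$ everywhere. Taking averages over $\PP^1(\F_q)$, we have
\[
\Av\bigl[(F\circ g_j)\,G^*\bigr]=\Av\bigl[(F\circ T^{2j})\,(G^*\circ(T')^{-2j})\bigr].
\]
For $j\le H$ this differs from $\Av[FG^*]$ by at most $4H\tau$. On the other hand, Lemma \ref{L_gap} gives $|\Av[(AF)G^*]|\le|\Av F|+H^{-\kappa}$. It remains to note that $\Av[FG^*]$ is $(q-1)/(q+1)$ times the average in the statement.
\end{proof}

\head{Twisted averages along horocycles.} Let $h(x):=\prod_{j=1}^d\max(0,1-|x_j|)$, so that $\sum_{n\in\Z^d}h(x-n)=1$ on $\R^d$. For $\theta\in\T^d$ define
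\[
\Xi_\theta(x):=\sum_{n\in\Z^d}h(x-n)\,e(\theta\cdot n).
\]
Then $\Xi_0=1$ and $|\Xi_\theta|\le1$. The functions $\Xi_\theta$ are Lipschitz uniformly in $\theta$, and $\Xi_\theta(x+n)=e(\theta\cdot n)\,\Xi_\theta(x)$ for $n\in\Z^d$.

We use two classical facts about $\mathbf G:=\mathrm{PSL}_2(\R)$ and its subgroup of translations $n_t:z\mapsto z+t$. In a unitary representation of $\mathbf G$, a vector fixed by all $n_t$ is fixed by $\mathbf G$ (\cite{Mo}). Next, let $g_{x,y}$ be the map $z\mapsto yz+x$. Then the images of Lebesgue measure on $[0,1]$ under $x\mapsto\Gamma g_{x,y}$ converge weakly to the Haar probability on $\Gamma\backslash\mathbf G$ as $y\to0$ (\cite{Sa}).

\begin{lemma}[\textbf{Uniform decay for one half}]\label{L_horo}
For every $\delta>0$,
\[
\sup_{\|\theta\|\ge\delta}\Bigl|\int_0^1\Xi_\theta(u(x+iy))\,dx\Bigr|\longrightarrow0\qquad\text{as }y\to0 .
\]
\end{lemma}

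\begin{proof}
Put $\Phi_\theta(g):=\Xi_\theta(u(gi))$. By (\ref{E_equiv}), $\Phi_\theta(\gamma g)=e(\theta\cdot\psi[\gamma])\Phi_\theta(g)$. So $\Phi_\theta$ belongs to the unitary representation of $\mathbf G$ induced from a character of $\Gamma$. For $\theta\ne0$ this character is nontrivial, because $\psi$ is onto. The representation then has no nonzero vector fixed by $\mathbf G$, and hence none fixed by all $n_t$. By the mean ergodic theorem, the averages
\[
\Phi_{\theta,k}(g):=2^{-k}\int_0^{2^k}\Phi_\theta(gn_t)\,dt
\]
satisfy $\|\Phi_{\theta,k}\|_2\to0$ as $k\to\infty$. These norms are continuous in $\theta$ and non-increasing in $k$. By Dini's theorem, the convergence is uniform on $\{\|\theta\|\ge\delta\}$.

Since $g_{x,y}n_t=g_{x+ty,y}$ and $u$ has period $1$, we have for every $k$
\[
\Bigl|\int_0^1\Xi_\theta(u(x+iy))\,dx\Bigr|\le\int_0^1|\Phi_{\theta,k}(g_{x,y})|\,dx .
\]
For fixed $k$, the functions $|\Phi_{\theta,k}|$, $\theta\in\T^d$, are $\Gamma$-invariant, bounded by $1$, and equicontinuous on compact sets. As $y\to0$, the right-hand side therefore tends to $\|\Phi_{\theta,k}\|_1\le\|\Phi_{\theta,k}\|_2$, uniformly in $\theta$. Now let $k\to\infty$.
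\end{proof}

We can now combine these ingredients.

\begin{proof}[\textbf{Proof of Theorem \ref{T_sieve}}]
\textbf{(i)} Let $H:=\max(H_0,\lceil K^{1/\kappa}\rceil)$, so that $\log H\ll\log 2K$. Since $K$ is bounded in terms of $\delta$ and $d$, only finitely many values of $H$ occur, and we may assume that $q$ is large in terms of $H$. Put $y_1:=H^2/q$ and
\[
x_a:=u(a/q+iy_1),\qquad x'_a:=v(a/q+iy_1)\qquad(a\in\F_q).
\]
The hyperbolic distance from $z_a$ to $a/q+iy_1$ is $\log(H^2\sqrt N)$. The functions $u$ and $v$ have the same Lipschitz constant, so (\ref{E_split}) gives
\begin{equation}\label{E_middle}
|m_q(a)-(x_a-x'_{a^*})|\ll\log H .
\end{equation}

\noindent\textbf{(ii)} We claim that
\begin{equation}\label{E_off}
\Av_{a\in\F_q^\times}\Xi_\theta(x_a)\,\overline{\Xi_\theta(x'_{a^*})}\ll H^{-\kappa}\qquad\text{whenever }\|\theta\|\ge\delta .
\end{equation}
A horizontal segment of Euclidean length $1/q$ at height $y_1$ has hyperbolic length $H^{-2}$. So $F(a):=\Xi_\theta(x_a)$ and $G(a):=\overline{\Xi_\theta(x'_a)}$ satisfy the assumptions of Lemma \ref{L_dec} with $\tau\ll H^{-2}$. For the same reason,
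\[
\Av_{a\in\F_q}F(a)=\int_0^1\Xi_\theta(u(x+iy_1))\,dx+O(H^{-2}).
\]
By Lemma \ref{L_horo}, the integral has modulus at most $H^{-2}$ once $q$ is large in terms of $\delta$ and $H$. Lemma \ref{L_dec} now yields (\ref{E_off}).

\smallskip\noindent\textbf{(iii)} Let $P(n):=|\sum_{\theta\in\Theta}c_\theta e(\theta\cdot n)|^2$ for $n\in\Z^d$. By (\ref{E_middle}) there is an integer $R\ll\log H$ with the following property. If $n,n'\in\Z^d$ and $h(x_a-n)h(x'_{a^*}-n')\neq0$, then $m_q(a)=n-n'+w$ for some $w\in\Z^d$ with $|w|\le R$. We have no control over $w$, but since $P\ge0$ we may sum over all its possible values:
\begin{align*}
P(m_q(a))&\le\sum_{|w|\le R}\ \sum_{n,n'\in\Z^d}h(x_a-n)\,h(x'_{a^*}-n')\,P(n-n'+w)\\
&=\sum_{|w|\le R}\ \sum_{\theta,\theta'\in\Theta}c_\theta\overline{c_{\theta'}}\,e((\theta-\theta')\cdot w)\ \Xi_{\theta-\theta'}(x_a)\,\overline{\Xi_{\theta-\theta'}(x'_{a^*})}.
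\end{align*}
Average over $a$, using $\Xi_0=1$ for $\theta=\theta'$ and (\ref{E_off}) for $\theta\neq\theta'$. As $(\sum|c_\theta|)^2\le K\sum|c_\theta|^2$, this gives
\[
\Av_{a\in\F_q^\times}P(m_q(a))\le(2R+1)^d\,(1+CKH^{-\kappa})\sum_{\theta\in\Theta}|c_\theta|^2 .
\]
Since $KH^{-\kappa}\le1$ and $R\ll\log2K$, we obtain (\ref{E_sieve}).
\end{proof}

\section{Proofs for Sections 2 and 3}\label{S_proofs}

\noindent\textbf{Consequences of the large sieve.} We start with the

\begin{proof}[\textbf{Proof of Theorem \ref{T_gen}}]
Let $L\subseteq\Z^d$ be the group generated by the differences, and let $L^\perp\subseteq\T^d$ be its annihilator. The index of $L$ is the cardinality of $L^\perp$, which a priori may be infinite.

With $C$ as in (\ref{E_sieve}), let $K$ be the least positive integer for which $\rho K>C(\log2K)^d$. Then $K\ll\rho^{-1}(\log(2/\rho))^d$. Put $\delta:=1/(4K)$, and let $q$ be large enough for Theorem \ref{T_sieve}.

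Suppose that $L^\perp$ contains a $\delta$-separated set $\Theta$ with $K$ elements. Fix $a_0\in B$ and take $c_\theta:=e(-\theta\cdot m_q(a_0))$. The sum on the left of (\ref{E_sieve}) then equals $K$ for every $a\in B$. Hence $\rho K^2\le C(\log2K)^dK$, contrary to the choice of $K$. So there is no such set.

It follows that $L^\perp$ has no element with $0<\|\theta\|<\delta$. Otherwise some multiple $\theta_1$ of it would satisfy $\delta\le\|\theta_1\|<2\delta$, and $0,\theta_1,\dots,(K-1)\theta_1$ would be $\delta$-separated. Being a group, $L^\perp$ is therefore itself $\delta$-separated, and so it has fewer than $K$ elements. This proves (\ref{E_index}). For the last assertion, take $\rho=1$ and let $\psi$ be an isomorphism.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T_dist}}]
The points of $\T^d$ of order at most $Q$ form a $Q^{-2}$-separated set, so (\ref{E_sieve}) applies to all its nonempty subsets $\Theta$.

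\smallskip\noindent\textbf{a)} Take $\Theta:=M^{-1}\Z^d/\Z^d$ and $c_\theta:=M^{-d}e(-\theta\cdot r)$. The left-hand side of (\ref{E_sieve}) is then $\nu_{q,M}(r)$, while $\sum|c_\theta|^2=M^{-d}$.

\smallskip\noindent\textbf{b)} The choice $c_\theta:=\overline{S_q(\theta)}$ in (\ref{E_sieve}), together with the Cauchy--Schwarz inequality, gives
\begin{equation}\label{E_dual}
\sum_{\theta\in\Theta}|S_q(\theta)|^2\le C(\log2|\Theta|)^d .
\end{equation}
By Cauchy--Schwarz and Parseval,
\[
\Delta_q(\ell)^2\le\ell^d\sum_r|\nu_{q,\ell}(r)-\ell^{-d}|^2=\sum_{\theta\text{ of order }\ell}|S_q(\theta)|^2 .
\]
Sum over $\ell\le Q$ and apply (\ref{E_dual}) with $|\Theta|\le Q^{d+1}$.

\smallskip\noindent\textbf{c)} If there are $K\ge1$ such points, then (\ref{E_dual}) gives $K\varepsilon^2\le C(\log2K)^d$, and the bound follows.
\end{proof}

\head{An argument with a fixed spectral gap.} Bourgain and Varj\'u \cite{BV} proved that if a finite set generates a Zariski dense subgroup of $\SL_2(\Z)$, then the Cayley graphs of its reductions modulo all integers $q$ form a family of expanders. For $(q,N)=1$, the matrices $T$ and $T'$ generate $\SL_2(\Z/q\Z)$. Hence every function $F$ on $\PP^1(\Z/q\Z)$ satisfies the Poincar\'e inequality
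\begin{equation}\label{E_poincare}
\Av|F-\Av F|^2\le C\bigl(\Av|F\circ T-F|^2+\Av|F\circ T'-F|^2\bigr).
\end{equation}
We play this off against the growth of the harmonic function $u$, much as in Gromov's proof of fixed point properties for random groups (\cite{G}).

\begin{proof}[\textbf{Proof of Theorem \ref{T_comp}}]
\textbf{(i)} Let $Z\supseteq\Z^d$ be the group of all $\theta\in\R^d$ with $\theta\cdot m_q(a)\in\Z$ for every unit $a$. The index in question is the cardinality of $Z/\Z^d$. It suffices to find $\varepsilon>0$, independent of $q$, such that $Z$ has no element with $0<|\theta|\le\varepsilon$.

Assume $\eta\le1/4$, let $\theta\in Z$, and put $u_\theta:=\theta\cdot u$. Define $F$ on $\PP^1(\Z/q\Z)$ by $F(a):=e(u_\theta(z_a))$ at units $a$, and by $F:=0$ elsewhere. The units make up a proportion at least $(\varphi(q)/q)^2\ge1-2\eta$ of the projective line. By (\ref{E_split}), we also have $F(a)=e(\theta\cdot v(z_{a^*}))$ at units.

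The points $z_a$ and $z_{a+1}$ are at distance at most $\sqrt N$. So the first formula for $F$ gives $|F(Ta)-F(a)|\ll|\theta|$ if $a$ and $Ta$ are units. Since $WT'=TW$, the second gives $|F(T'a)-F(a)|\ll|\theta|$ if $a$ and $T'a$ are units. Now (\ref{E_poincare}) shows that $\Av|F-\Av F|^2\ll|\theta|^2+\eta$. Consequently,
\begin{equation}\label{E_upper}
\Av_{a\bmod q}\bigl|e(u_\theta(z_{a+k}))-e(u_\theta(z_a))\bigr|^2\ll|\theta|^2+\eta\qquad\text{uniformly in }k .
\end{equation}

\noindent\textbf{(ii)} Write $\sum_j\theta_jf_j(z)=\sum_{n\ge1}b_ne(nz)$. This cusp form is nonzero for $\theta\neq0$, because $\psi$ is onto. By Rankin's theorem \cite{R}, $x^{-2}\sum_{n\le x}|b_n|^2$ converges to a positive multiple of its squared Petersson norm. These are quadratic forms in $\theta$, so the convergence is uniform for $|\theta|=1$. By partial summation, for every integer $K\ge4$ and all $q\ge q_0(K)$,
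\begin{equation}\label{E_rankin}
\sum_{q/K\le n\le q/2}\frac{|b_n|^2}{n^2}\ge c\,|\theta|^2\log K .
\end{equation}
Parseval's identity gives
\[
\int_0^1\bigl|u_\theta(x+\tfrac kq+iy_0)-u_\theta(x+iy_0)\bigr|^2dx
=2\sum_{n\ge1}\frac{|b_n|^2}{n^2}\sin^2\Bigl(\frac{\pi nk}q\Bigr)e^{-4\pi ny_0}.
\]
For $q/K\le n\le q/2$, the exponential is at least $e^{-2\pi}$, and the squared sine has average at least $1/4$ over $1\le k\le K$. Replacing $x$ by the nearest point $a/q$ changes the values of $u_\theta$ by $O(|\theta|)$. In view of (\ref{E_rankin}), we get
\begin{equation}\label{E_lower}
\Av_{1\le k\le K}\ \Av_{a\bmod q}|u_\theta(z_{a+k})-u_\theta(z_a)|^2\ge(c\log K-C)\,|\theta|^2 .
\end{equation}

\noindent\textbf{(iii)} There is $\varepsilon=\varepsilon(K)>0$ such that, for $|\theta|\le\varepsilon$, all differences in (\ref{E_lower}) have modulus at most $1/2$. As $|e(t)-1|\ge4|t|$ for $|t|\le1/2$, the estimates (\ref{E_upper}) and (\ref{E_lower}) then give
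\[
c\,|\theta|^2\log K\le C(|\theta|^2+\eta).
\]
Fix $K$ with $c\log K\ge2C$. Then every $\theta\in Z$ with $|\theta|\le\varepsilon$ satisfies $|\theta|^2\le\eta$.

Finally, choose $\eta<\min(\varepsilon^2/4,\,1/q_0(K))$. The assumption on $q$ gives $q\ge1/\eta$, so (\ref{E_rankin}) is available. An element of $Z$ with $0<|\theta|\le\varepsilon$ would have a multiple whose norm lies in $(\varepsilon/2,\varepsilon]$, and this is impossible.
\end{proof}

\section{Application to elliptic curves}

\noindent\textbf{Symbols and twisted $L$-values.} Let $E/\Q$ be an elliptic curve of conductor $N$, with newform $f$ and with real and imaginary periods $\Omega^+$ and $\Omega^-$. Fix a sign $\pm$, and put
\[
I(r):=2\pi i\int_{i\infty}^rf(z)\,dz,\qquad [r]^\pm:=\frac{I(r)\pm I(-r)}{2\Omega^\pm}\qquad(r\in\Q).
\]
The $[r]^\pm$ are rational numbers with bounded denominators. For a nontrivial character $\chi$ modulo a prime $q$, with $\chi(-1)=\pm1$ and Gauss sum $\tau(\chi)$, Birch's formula (\cite{MTT}, \S I.8) reads
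\[
\mathcal L(\chi):=\frac{\tau(\chi)L(E,\overline\chi,1)}{\Omega^\pm}=\sum_{a\in\F_q^\times}\chi(a)\,[a/q]^\pm .
\]
For characters of the other parity, the sum on the right vanishes.

The rule $\{r,r'\}\mapsto[r']^\pm-[r]^\pm$ defines a nonzero homomorphism $H_1(X_0(N),\Z)\to\Q$. It has the form $t\psi$ with $t\in\Q^\times$ and $\psi$ onto $\Z$, and then
\begin{equation}\label{E_affine}
[a/q]^\pm=[1/q]^\pm+t\,m_q(a).
\end{equation}
Theorem \ref{T_dist} with $d=1$ thus describes the distribution of $[a/q]^\pm$ modulo $\ell$, for all $\ell$ outside a finite set which depends only on $E$. Theorem \ref{T_gen} leads to

\begin{theorem}[\textbf{Non-vanishing modulo $\ell$ for every large prime conductor}]\label{T_L}
Let $\operatorname{ord}_\ell$ denote any extension of the $\ell$-adic valuation to $\overline\Q$, and let $\chi$ range over the nontrivial characters modulo $q$ with $\chi(-1)=\pm1$.

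\noindent\textbf{a)} There are positive integers $D$ and $q_0$, depending only on $E$, such that for all primes $q\ge q_0$ and all primes $\ell$,
\[
\min_\chi\operatorname{ord}_\ell\mathcal L(\chi)\le\operatorname{ord}_\ell\bigl(D(q-1)\bigr).
\]

\noindent\textbf{b)} For every $k\ge1$ there is $\ell_1=\ell_1(E,k)$ such that, for all primes $\ell,q\ge\ell_1$ with $\ell\nmid q-1$, at least $k$ of the characters $\chi$ satisfy $\operatorname{ord}_\ell\mathcal L(\chi)=0$.
\end{theorem}

\begin{proof}
\textbf{a)} By Theorem \ref{T_gen} and (\ref{E_affine}), the differences $[a/q]^\pm-[a'/q]^\pm$ generate a subgroup of bounded index in $t\Z$. It therefore contains a positive integer $D$ which does not depend on $q$. Fourier inversion gives
\[
(q-1)\bigl([a/q]^\pm-[a'/q]^\pm\bigr)=\sum_\chi\bigl(\overline\chi(a)-\overline\chi(a')\bigr)\mathcal L(\chi).
\]
So $D(q-1)$ is a linear combination of the $\mathcal L(\chi)$ whose coefficients are algebraic integers.

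\smallskip\noindent\textbf{b)} For $0\le j<k$, the function $r\mapsto[2^jr]^\pm$ is the symbol of the cusp form $2^jf(2^jz)$ of level $N':=2^kN$. It defines a homomorphism $\psi_j:H_1(X_0(N'),\Z)\to\Q$. These cusp forms are linearly independent, and a cusp form is determined by the real parts of its periods, and also by their imaginary parts. Hence the $\psi_j$ are linearly independent over $\Q$. For large $\ell$ they are then $\ell$-integral and linearly independent modulo $\ell$.

By Theorem \ref{T_gen} for $\Gamma_0(N')$, the classes $\{1/q,a/q\}$ span $H_1(X_0(N'),\F_\ell)$ when $\ell$ and $q$ are large. So no nontrivial $\F_\ell$-linear combination of the $k$ functions $a\mapsto[2^ja/q]^\pm\bmod\ell$ is constant on $\F_q^\times$. It follows that the multiplicative translates of $a\mapsto[a/q]^\pm$ span, modulo constants, a space of dimension at least $k$ over $\overline\F_\ell$.

Since $\ell\nmid q-1$, the reductions of the characters modulo $q$ form a basis of the $\overline\F_\ell$-valued functions on $\F_q^\times$. The dimension just considered is therefore the number of nontrivial characters at which $a\mapsto[a/q]^\pm$ has a nonzero Fourier coefficient. By Birch's formula, this is the number of $\chi$ with $\operatorname{ord}_\ell\mathcal L(\chi)=0$.
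\end{proof}

\end{document}
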